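\documentclass{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmlocal}{Theorem \ref{thm:local}}
\newtheorem*{corlocal}{Corollary \ref{cor:order}}
\newtheorem*{thmglobal}{Theorem \ref{thm:global}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Ca}{\mathcal C}
\newcommand{\Oa}{\mathcal O}
\newcommand{\Ta}{\mathcal T}
\newcommand{\Ma}{\mathcal M}
\newcommand{\GT}{\widehat{\mathrm{GT}}}
\newcommand{\PaRB}{\mathsf{PaRB}}
\newcommand{\Sk}{\mathbf{Sk}}
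\newcommand{\nE}{\mathsf E}
\newcommand{\nF}{\mathsf F}
\newcommand{\nK}{\mathsf K}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\spe}{sp}

\begin{document}

\begin{center}
\textbf{\large Galois Symmetry of Quantum Groups and Quantized Character Stacks}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
The absolute Galois group of a field $k\subset\C$ acts on the \'etale local systems on any curve over $k$. We show that this action extends to the profinite completion of the quantized character stack defined by factorization homology. The quantum parameter transforms by the cyclotomic character. The result is integral and includes all roots of unity.

The local input is an arithmetic Drinfeld--Kohno theorem. Over the profinite completion of $\Z[q^{\pm1}]$, the twist of the representation category of Lusztig's quantum group by an element $(\lambda,f)$ of the profinite Grothendieck--Teichm\"uller group is the representation category at $q^\lambda$. The identification is explicit and satisfies the group law.

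As applications, the category of representations of a quantum group at a root of unity in characteristic $p$ depends only on the order of that root, in every Lie type, and Frobenius acts on the quantized moduli of $\ell$-adic local systems on a curve with good reduction.
\end{abstract}

\tableofcontents

\section{Introduction}
This paper shows that the quantization of character stacks respects the arithmetic of algebraic curves. Ben-Zvi, Brochier and Jordan \cite{BBJ} quantize the stack of $G$-local systems on a surface $\Sigma$ by integrating the representation category of the quantum group over $\Sigma$, and Cooke \cite{Coo} identifies the result with a skein category. Karlsson, Keller, M\"uller and Pulmann \cite{KKMP} make this into a general local-to-global principle for categorical deformation quantization; see \cite{FGK} for a derived approach. Their main application starts from Drinfeld's equivalence between the quantum group and the Drinfeld category over $\C[[\hbar]]$, and deduces that two known quantizations agree on every surface.

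These constructions use the topology of $\Sigma$. Suppose now that $\Sigma=X(\C)$ for a curve $X$ over a field $k\subset\C$. Local systems with finite or $\ell$-adic coefficients are then algebraic objects, and $\Gamma_k=\Gal(\bar k/k)$ acts on their moduli. This symmetry does not come from homeomorphisms of $\Sigma$. \emph{Does it survive quantization?}

The group $G=\mathbb G_m$ indicates what to expect. Its skein algebra is a quantum torus, with $e_ae_b=q^{\langle a,b\rangle}e_{a+b}$ for $a,b\in H_1(\Sigma)$. An element $\sigma\in\Gamma_k$ acts on $H_1(\Sigma,\widehat\Z)$ and multiplies the intersection pairing by the cyclotomic character $\chi(\sigma)$. So one has to complete profinitely, and $\sigma$ has to send $q$ to $q^{\chi(\sigma)}$. For non-abelian $G$ there is no such formula. A Galois element turns a link into a profinite object, and it is not apparent that the skein relations are preserved.

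The local-to-global principle reduces the question to a disc. Drinfeld \cite{Dri} showed that the profinite Grothendieck--Teichm\"uller group $\GT$, which contains $\Gal(\bar\Q/\Q)$, twists the associator and braiding of any braided category with profinite morphism spaces. We must identify the twisted quantum group, coherently in $\sigma$. Over $\Q_\ell[[\hbar]]$ the existence of some identification follows from Drinfeld's classification of deformations. Formal Galois actions on tangles are studied in \cite{KT}, and Marin \cite{Mar05,Mar08} proves such rigidity statements for Hecke algebra and Burau representations. Furusho \cite{Fur} constructs a Galois action on a group of profinite knots. The factorizable sheaves of \cite{BFS} suggest that quantum groups at roots of unity should have an \'etale meaning as well.

Deformation theory does not reach the integral statement. It introduces denominators, whereas the Galois group only acts on bounded local systems. Moreover, near a non-trivial root of unity the category is not a deformation of a symmetric one, and the twisted associator need not be close to the original. We give a direct construction which avoids both difficulties.

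\subsection*{Outline and summary of results}
Part I proves the local theorem, and Part II integrates it over curves.

\paragraph{Notation.}
Throughout, $G$ is a split connected reductive group and $q=v^D$, where $D$ clears the denominators of the invariant form on weights. The coefficient ring $\Lambda$ is the profinite completion of $\Z[v^{\pm1}]$. Thus $v^\lambda\in\Lambda$ is defined for all $\lambda\in\widehat\Z$. We write $\Ca$ for the category of modules over Lusztig's divided power quantum group which are free of finite rank over $\Lambda$, and $\Ca_\lambda$ for the same category with parameter $v^\lambda$.

\paragraph{Part I: An arithmetic Drinfeld--Kohno theorem.}
For $\sigma=(\lambda,f)\in\GT$, let $\Ca^\sigma$ be Drinfeld's twist of $\Ca$.

\begin{thmlocal}
There are explicit isomorphisms of balanced braided $\Lambda$-linear categories
\[\Ca^\sigma\xrightarrow{\ \cong\ }\Ca_\lambda ,\]
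equal to the identity on underlying weight spaces. They satisfy the group law of $\GT$, depend continuously on $\sigma$, and are the identity modulo $v-1$.
\end{thmlocal}

We use the fibre functor of Etingof and Kazhdan \cite{EK2,EK6}, in a categorical form close to that of \v Severa \cite{Sev}. We read off generators from the $R$-matrix as in \cite{FRT}. In those works invertibility of the tensor structure is automatic, since it is the identity modulo $\hbar$, and integrality is not at issue. The new steps are a proof of invertibility without a small parameter (Section \ref{sec:fibre}) and a proof that the new divided powers are integral (Section \ref{sec:reconstruction}).

Forgetting the associator already gives a statement in modular representation theory.

\begin{corlocal}
Let $\zeta,\zeta'$ be roots of unity of the same order in an algebraically closed field of characteristic $p>0$. The categories of integrable modules over Lusztig's quantum groups at $\zeta$ and at $\zeta'$ are isomorphic, linearly over the field and compatibly with weight spaces and tensor products.
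\end{corlocal}

In particular, simple characters, tilting characters and decomposition numbers depend only on $p$ and the order of $\zeta$. There is no restriction on $p$, the order or the type, and $\zeta,\zeta'$ need not be conjugate over $\F_p$. The analogue for cyclotomic Hecke algebras of type A is due to Brundan and Kleshchev \cite{BK}. We do not know an earlier proof for general $G$.

\paragraph{Part II: Galois action on factorization homology.}
Section \ref{sec:conf} constructs the Galois action on the fundamental groupoids of framed configuration spaces of $X$, compatibly with cabling. This uses Deligne's tangential base points \cite{Del} in the manner of Ihara and Matsumoto \cite{IM}. Logarithmic constructions of closely related actions are given in \cite{Vai,BHK}; we include a proof of the strict framed version that we need.

In Section \ref{sec:skein} we consider the skein category $\Sk(\Sigma)$ of tilting modules over $\Lambda$. Its finite modules play the role of finite length sheaves on the quantized character stack. Let $\widehat S(\Sigma)$ be the completion of the skein algebra with respect to them.

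\begin{thmglobal}
Let $X$ be a smooth geometrically connected curve over $k\subset\C$, proper or not, and let $\Sigma=X(\C)$. Then $\Gamma_k$ acts on the category of finite $\Sk(\Sigma)$-modules and on the ring $\widehat S(\Sigma)$. One has $\sigma(v)=v^{\chi(\sigma)}$, and at $v=1$ the action is Galois conjugation of \'etale local systems.
\end{thmglobal}

Over $\Z_\ell[[v-1]]$, the integral counterpart of $\C[[\hbar]]$, the ring $\widehat S(\Sigma)$ is the full profinite completion of the skein algebra (Proposition \ref{prop:completion}). For a curve with good reduction over a finite field $\F$ of characteristic different from $\ell$, we obtain a Frobenius automorphism with $v\mapsto v^{|\F|}$ (Corollary \ref{cor:frob}). This automorphism is constructed from a lift of the curve to characteristic zero. We do not prove that it is independent of the lift.

\part{An arithmetic Drinfeld--Kohno theorem}

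\section{Background on quantum groups and $\GT$}
In this section we fix conventions and collect the standard facts used later.

\subsection{The coefficient ring}
The ring
\[\Lambda=\varprojlim_N\ \Z[v^{\pm1}]/(N,v^N-1)\]
is the product of the completions of $\Z[v^{\pm1}]$ at its maximal ideals. Each factor is a domain containing $\Z[v^{\pm1}]$, and $\Lambda_\ell=\Z_\ell[[v-1]]$ is one of them. A unit of a profinite commutative ring makes that ring a $\Lambda$-algebra.

Let $\mathbb K$ be the product of the fraction fields of the factors. Linear algebra over $\mathbb K$ is done factor by factor. For $\lambda\in\widehat\Z^\times$, the map $v\mapsto v^\lambda$ is an automorphism of $\Lambda$. Hence $v^\lambda$ is transcendental over $\Q$ in every factor of $\mathbb K$.

\subsection{Lattices in category $\Oa$}
Let $\mathsf P$ be the weight lattice of $G$ and $\alpha_i$ the simple roots. Fix a Weyl-invariant symmetric form $\mathsf P\times\mathsf P\to\frac1D\Z$ with $(\alpha_i,\alpha_i)=2d_i$ and $d_i\in\Z_{>0}$. Put $q=v^D$ and $q_i=q^{d_i}$. We assume that there are weights $\omega_i$ with $\langle\omega_i,\alpha_j^\vee\rangle=\delta_{ij}$, and fix them. This holds after passing to a finite cover of $G$. Since all our functors preserve weights, the results for $G$ follow by restriction. Choose a linear \emph{height} function $\hgt\colon\mathsf P\to\Q$ with $\hgt\alpha_i=1$.

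On a $\mathsf P$-graded module, $K_i$ acts by $q^{(\alpha_i,\mu)}$ in weight $\mu$. The generators $E_i,F_i$ have degrees $\pm\alpha_i$. They satisfy the quantum Serre relations and
\begin{equation}\label{eq:EF}
[E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}} .
\end{equation}
The coproduct is
\begin{equation}\label{eq:coproduct}
\Delta E_i=E_i\otimes K_i+1\otimes E_i,\qquad \Delta F_i=F_i\otimes1+K_i^{-1}\otimes F_i .
\end{equation}

\begin{definition}
An object of $\Oa$ is a $\mathsf P$-graded $\Lambda$-module $V$ with an action of the quantum group on $V_{\mathbb K}$, such that
\begin{itemize}
\item each $V_\mu$ is free of finite rank, and the weights lie in finitely many sets $\nu-\sum_i\Z_{\ge0}\alpha_i$;
\item the divided powers $E_i^{(n)}$ and $F_i^{(n)}$ preserve $V$.
\end{itemize}
The objects of finite rank form the subcategory $\Ca$. Replacing $v$ by $v^\lambda$ defines $\Oa_\lambda\supset\Ca_\lambda$.
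\end{definition}

The category $\Oa$ is braided by $c=\mathrm{flip}\circ\kappa\Theta$. Here $\kappa$ acts by $q^{(\mu,\nu)}$ on $V_\mu\otimes W_\nu$, and
\[\Theta=1+\sum_i(q_i-q_i^{-1})E_i\otimes F_i+\cdots\]
is the quasi-$R$-matrix, which is integral \cite[\S24.1]{Lus}. The category $\Ca$ is ribbon. Its twist $\theta$ acts by $q^{(\mu,\mu+2\rho)}$ on the irreducible $\mathbb K$-module of highest weight $\mu$.

Let $H(V)\subset V$ be the module of \emph{singular} vectors, those killed by all $E_i$. The Verma module $M_\mu$ represents $H(-)_\mu$ on $\Oa$. For dominant $\mu$, the Weyl module represents it on $\Ca$. We denote the Weyl module of weight $\omega_i$ by $W_i$, its generator by $w_i$, and put $w_i'=F_iw_i$. The vector $w_i'$ spans the part of $W_i$ of height $\hgt\omega_i-1$, and $\omega_i-2\alpha_i$ is not a weight.

Let $U^\pm$ be the algebras generated by the $E_i^{(n)}$ and the $F_i^{(n)}$ respectively. Restriction to graded $U^-$-modules has an exact right adjoint
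\[I(Q)_\mu=\bigoplus_\beta\Hom_\Lambda(U^+_\beta,Q_{\mu+\beta}).\]
We apply it only to modules $Q$ which satisfy the first condition in the definition of $\Oa$. The \emph{dual Verma module} $A_\nu$ is $I$ of the rank one module of weight $\nu$. Put $A=A_0$. In both $M_\nu$ and $A_\nu$ we write $1_\nu$ for the top vector and $\eps$ for the functional which takes its coefficient.

\begin{lemma}\label{lem:coind}
Let $V\in\Oa$.
\begin{enumerate}[(a)]
\item The counit identifies $H(I(Q))$ with $Q$.
\item The natural map $I(Q)\otimes V\to I(Q\otimes V)$ is an isomorphism.
\item If all weights of $V$ have height at most $\hgt\nu$, then composition with $\eps$ identifies $\Hom(V,A_\nu)$ with the dual of $V_\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds because $U^+$ acts on $I(Q)$ by right translation, and (c) is the adjunction. The map in (b) sends $\phi\otimes x$ to $u\mapsto\sum\phi(u_{(1)})\otimes u_{(2)}x$. By \eqref{eq:coproduct} it is triangular for the height of $x$, with powers of $q$ on the diagonal.
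\end{proof}

\subsection{Twisting by $\GT$}
Let $\PaRB$ be the operad in groupoids of parenthesized ribbon braids, with $\PaRB(0)$ a point. Its algebras are balanced braided categories with strict unit. The group $\GT$ is the group of automorphisms of its profinite completion which fix the objects \cite{Dri,BHR}. An element $\sigma=(\lambda,f)$ acts on the braiding, associator and twist by
\[c\mapsto c\,(c^2)^{(\lambda-1)/2},\qquad a\mapsto af,\qquad \theta\mapsto\theta^\lambda .\]
Here $\lambda\in\widehat\Z^\times$, and $f$ lies in the closed commutator subgroup of the profinite pure braid group on three strands.

Pure braids act on the weight spaces of tensor products in $\Oa$ through the profinite groups $\mathrm{GL}_N(\Lambda)$. So these formulas define a braided category $\Oa^\sigma$ and a balanced category $\Ca^\sigma$. The underlying categories and tensor product functors are unchanged, and $(\Oa^\sigma)^\tau=\Oa^{\sigma\tau}$.

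Write $q'=q^\lambda$. For singular vectors $h,h'$ of weights $\mu,\nu$ we have $c(h\otimes h')=q^{(\mu,\nu)}h'\otimes h$. Pure braids therefore act on a tensor product of homogeneous singular vectors through a character, and this character kills $f$. It follows that in $\Oa^\sigma$
\begin{equation}\label{eq:singular}
a\big((h\otimes h')\otimes h''\big)=h\otimes(h'\otimes h''),\qquad c(h\otimes h')=q'^{(\mu,\nu)}h'\otimes h
\end{equation}
for singular $h,h',h''$.

\section{An integral fibre functor}\label{sec:fibre}
We now make the forgetful functor from $\Oa^\sigma$ to graded $\Lambda$-modules monoidal. In this section all braidings and associators are those of $\Oa^\sigma$. Associators are omitted from the notation.

\subsection{Construction}
By Lemma \ref{lem:coind}(c) there is a unique morphism $m\colon A_\nu\otimes A_{\nu'}\to A_{\nu+\nu'}$ preserving top vectors, and $1_0$ defines a morphism $\Lambda\to A$. Comparing top vectors and using \eqref{eq:singular}, we see that $m$ is associative and unital in $\Oa^\sigma$, and that $mc=q'^{(\nu,\nu')}m$. In particular $A$ is a commutative algebra in $\Oa^\sigma$.

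The functor $A\otimes-$ is therefore lax monoidal, with structure maps
\[\pi_{U,V}=(m\otimes\id)(\id\otimes c_{U,A}\otimes\id)\colon(A\otimes U)\otimes(A\otimes V)\to A\otimes(U\otimes V).\]
By \eqref{eq:singular}, $H$ is lax monoidal as well. Lemma \ref{lem:coind} shows that $\eps\otimes\id\colon H(A\otimes V)\to V$ is an isomorphism. Denote its inverse by $x\mapsto h_x$.

\begin{definition}
The lax monoidal structure $J=J^\sigma$ on the forgetful functor is the one transported from $H(A\otimes-)$:
\begin{equation}\label{eq:J}
J_{U,V}(x\otimes y)=(\eps\otimes\id)\,\pi_{U,V}(h_x\otimes h_y).
\end{equation}
\end{definition}

If $x$ is singular then $h_x=1_0\otimes x$. The unit axiom gives
\begin{equation}\label{eq:Jsingular}
J(x\otimes y)=x\otimes y\qquad\text{for singular }x,y.
\end{equation}

\subsection{Invertibility and triangularity}

\begin{proposition}\label{prop:J}
The maps $J_{U,V}$ are invertible over $\Lambda$. Define $R_{V,U}\in\End(V\otimes U)$ by
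\[\mathrm{flip}\circ R_{V,U}=J_{U,V}^{-1}\,c_{V,U}\,J_{V,U}.\]
Then $R_{V,U}=\kappa'\Theta_{V,U}$, where $\kappa'$ acts by $q'^{(\mu,\nu)}$ on $V_\mu\otimes U_\nu$, and $\Theta_{V,U}-1$ strictly lowers the height of the second factor.
\end{proposition}
\begin{proof}
Fix $V$. Suppose that $N\in\Oa$ is equipped with morphisms $r\colon N\otimes A\to N$ and $l\colon A\otimes N\to N$. Then $r\otimes\id$ and $(l\otimes\id)(\id\otimes c_{V,N})$ induce maps
\[\rho_N\colon H(N)\otimes H(A\otimes V)\to H(N\otimes V),\qquad
\rho'_N\colon H(A\otimes V)\otimes H(N)\to H(N\otimes V).\]
They are natural for morphisms commuting with $r$ and $l$.

\emph{Step 1: $N=A_\nu$, with $r=l=m$.} For all $\nu,\xi\in\mathsf P$ define
\[j_\nu\colon H(A_\xi\otimes V)\to H(A_{\nu+\xi}\otimes V),\qquad j_\nu(h)=(m\otimes\id)(1_\nu\otimes h).\]
Apply \eqref{eq:singular} to $1_{\nu'},1_\nu,h$. Associativity of $m$ then gives $j_{\nu'}j_\nu=j_{\nu'+\nu}$. Also $j_0=\id$. So $j_\nu$ is invertible. Since $H(A_\nu)=\Lambda1_\nu$, the map $\rho_{A_\nu}$ is invertible.

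We have $l=r\,c_{A,A_\nu}$. By the hexagon identity, $\rho'_{A_\nu}$ is induced by $(r\otimes\id)c_{A\otimes V,A_\nu}$. For $h$ of weight $\mu$, equation \eqref{eq:singular} now yields
\begin{equation}\label{eq:diagonal}
\rho'_{A_\nu}(h\otimes1_\nu)=q'^{(\mu,\nu)}\rho_{A_\nu}(1_\nu\otimes h).
\end{equation}

\emph{Step 2: $N=A\otimes U$, with $l=m\otimes\id$ and $r=(m\otimes\id)(\id\otimes c_{U,A})$.} Use the associator and $\eps$ to identify $H(N\otimes V)$ with $U\otimes V$. By the definition of $\pi$ and the hexagon identity,
\[\rho_N=J_{U,V},\qquad \rho'_N=c_{V,U}J_{V,U}.\]

Let $U^{\le d}$ be the sum of the weight spaces of height at most $d$. It is a $U^-$-submodule. Thus $N\cong I(U)$ is filtered by the submodules $N^d=I(U^{\le d})$, and
\[\mathrm{gr}^dN=\bigoplus_{\hgt\nu=d}A_\nu\otimes U_\nu .\]
All weights of $N^d$ have height at most $d$. By adjunction, every morphism to $N$ from a module with this property lands in $N^d$. The weights of $A$ have height at most zero, so $r$ and $l$ preserve the filtration. They are the identity on $N\otimes1_0$ and $1_0\otimes N$. By Lemma \ref{lem:coind}(c), they therefore induce $m\otimes\id$ on each $A_\nu\otimes U_\nu$.

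Lemma \ref{lem:coind} gives $H(N^d)=U^{\le d}$ and $H(N^d\otimes V)\cong U^{\le d}\otimes V$. Hence $H$ commutes with passing to associated graded modules, both for $N$ and for $N\otimes V$. The induced filtrations are finite in each total weight. So $\rho_N$ and $\rho_N'$ are filtered maps whose graded pieces are the maps of Step 1. It follows that $\rho_N$ is invertible and that $\rho_N^{-1}\rho'_N$ respects the filtration of $U$. Its diagonal part is given by \eqref{eq:diagonal}.
\end{proof}

The next identity will give both integrality and the group law.

\begin{lemma}\label{lem:counit}
For $x\in V$ we have $(\eps\otimes\id)J_{A,V}^{-1}(h_x)=x$.
\end{lemma}
\begin{proof}
The morphism $m\otimes\id\colon A\otimes(A\otimes V)\to A\otimes V$ induces, on singular vectors, a linear map $e\colon A\otimes V\to V$. The vector $h_x$ is singular, so it corresponds to $1_0\otimes h_x$. The unit axiom gives $e(h_x)=x$.

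It remains to show that $eJ_{A,V}=\eps\otimes\id$. Since $A$ is associative and commutative, $(m\otimes\id)\pi_{A,V}$ may be computed by first multiplying the two factors in the left bracket of $(A\otimes A)\otimes(A\otimes V)$. For $y\in A$, the vector $m(h_y)$ is singular in $A$, so it equals $\eps(y)1_0$. Hence $h_y\otimes h_x$ is sent to $\eps(y)h_x$.
\end{proof}

\section{Reconstruction of the quantum group}\label{sec:reconstruction}
In this section we extract new Chevalley generators from $R$. We show that they satisfy the relations at $q'=q^\lambda$, that their divided powers are integral, and that $R$ is their universal $R$-matrix.

\subsection{Chevalley generators}
Put $q_i'=q_i^\lambda$ and $b_i=q_i'-q_i'^{-1}$. Let $\nK_i$ act by $q'^{(\alpha_i,\mu)}$ in weight $\mu$.

\begin{definition}\label{def:generators}
For $V\in\Oa$, define operators $\nE_i,\nF_i$ of degrees $\pm\alpha_i$ on $V_{\mathbb K}$ by
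\begin{align*}
\Theta_{V,W_i}(x\otimes w_i)&=x\otimes w_i+b_i\,\nE_ix\otimes w_i'+\cdots,\\
\Theta_{W_i,V}(w_i'\otimes x)&=w_i'\otimes x+b_i\,w_i\otimes\nF_ix .
\end{align*}
The omitted terms have lower height in $W_i$. We write $V^\sigma$ for $V$ equipped with these operators.
\end{definition}

The operators $\nE_i,\nF_i$ commute with all morphisms of $\Oa$. In particular the $\nE_i$ kill $H(V)$, because every homogeneous singular vector is the image of the top vector of a Verma module.

\begin{lemma}\label{lem:relations}
\begin{enumerate}[(a)]
\item The map $J\colon V^\sigma\otimes V'^\sigma\to(V\otimes V')^\sigma$ intertwines $\nE_i$ and $\nF_i$, when they act on the source by the formulas \eqref{eq:coproduct}.
\item We have $\nE_iw_i'=w_i$ and $\nF_iw_i=w_i'$. The relation \eqref{eq:EF} holds with parameter $q'$.
\item For $V\in\Ca$ the Serre relations hold. If $V_{\mathbb K}$ is irreducible, so is $V^\sigma_{\mathbb K}$.
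\end{enumerate}
\end{lemma}
\begin{proof}
(a) Transported by $J$, the hexagon identities read $R_{V\otimes V',W}=R_{13}R_{23}$ and $R_{W,V\otimes V'}=R_{13}R_{12}$. Equivalently,
\[\Theta_{V\otimes V',W}=(\kappa_{23}'^{-1}\Theta_{13}\kappa'_{23})\Theta_{23},\qquad
\Theta_{W,V\otimes V'}=(\kappa_{12}'^{-1}\Theta_{13}\kappa'_{12})\Theta_{12}.\]
Take $W=W_i$ and the matrix coefficient between $w_i$ and $w_i'$. There is no height strictly between these two vectors, so exactly one of the two factors acts non-diagonally. The conjugations contribute $\nK_i$ and $\nK_i^{-1}$ respectively. This gives \eqref{eq:coproduct}.

(b) Write $\Theta(w_i'\otimes w_i)=w_i'\otimes w_i+b_ie\,w_i\otimes w_i'$ with $e\in\mathbb K$. Then $\nE_iw_i'=ew_i$ and $\nF_iw_i=ew_i'$. Put $s=(\omega_i,\omega_i-\alpha_i)$. On the rank two weight space of $W_i\otimes W_i$ of weight $2\omega_i-\alpha_i$, the operator $\mathrm{flip}\circ R$ has trace $q'^sb_ie$. The untwisted braiding has eigenvalues $q^sq_i$ and $-q^sq_i^{-1}$ there. The eigenvalues of the twisted braiding are their $\lambda$-th powers, and $\lambda$ is odd. So the trace is $q'^sb_i$, and $e=1$.

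By (a), $\mathrm{flip}\circ R_{W_j,V}$ commutes with $\nE_i$. This means
\[\Theta(\nE_i\otimes\nK_i+1\otimes\nE_i)=(\nE_i\otimes\nK_i^{-1}+1\otimes\nE_i)\Theta .\]
Apply both sides to $w_j'\otimes x$ and take the coefficient of $w_j$. We obtain
\[\delta_{ij}\nK_ix+b_j\nF_j\nE_ix=\delta_{ij}\nK_i^{-1}x+b_j\nE_i\nF_jx ,\]
which is \eqref{eq:EF}.

(c) On a finite-dimensional module the Serre relations follow from \eqref{eq:EF}. Indeed, $\End(V_{\mathbb K})$ is finite-dimensional for the adjoint action of the $i$-th quantum $\mathfrak{sl}_2$. For $j\ne i$, the operator $\nE_j$, multiplied by a suitable power of $\nK_j$, is a lowest weight vector of weight $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$. It is therefore killed by $(\mathrm{ad}\,\nE_i)^{1-a_{ij}}$, which is the Serre relation. The argument for the $\nF_i$ is the same. Finally, $q'$ is transcendental, so finite-dimensional modules are determined by their characters \cite[Chapter 5]{Jan96}. The character of $V^\sigma$ is that of $V$.
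\end{proof}

By Lemma \ref{lem:relations}(a) and \eqref{eq:Jsingular}, the map
\begin{equation}\label{eq:shift}
A_\xi\to A_{\nu+\xi},\qquad x\mapsto mJ(1_\nu\otimes x)
\end{equation}
commutes with $\eps$ and with all $\nE_i$.

\begin{lemma}\label{lem:dualverma}
The Serre relations hold on $A_\nu^\sigma$. The only vectors in $(A_\nu)_{\mathbb K}$ killed by all $\nE_i$ are the multiples of $1_\nu$.
\end{lemma}
\begin{proof}
Let $\mathfrak f$ be the free $\mathbb K$-algebra on the $\nE_i$. Let $\mathfrak i_\nu\subset\mathfrak f$ consist of those $u$ with $\eps\circ u=0$ on $A_\nu$. By \eqref{eq:shift}, $\mathfrak i_{\nu+\xi}\subset\mathfrak i_\xi$ for all $\nu,\xi$. So $\mathfrak i_\nu$ does not depend on $\nu$.

Fix a degree $\beta$ and take $\nu$ sufficiently dominant. Over $\mathbb K$, the weight space $(A_\nu)_{\nu-\beta}$ lies in the image of the Weyl module, which is irreducible for the new operators. Hence $\mathfrak i_\nu$ agrees in degree $\beta$ with the Serre ideal. Thus $\mathfrak i_\nu$ is the Serre ideal for every $\nu$. Comparing dimensions, the pairing $(u,x)\mapsto\eps(ux)$ between $\mathfrak f/\mathfrak i_\nu$ and $(A_\nu)_{\mathbb K}$ is perfect in each degree. This proves the second assertion and the Serre relations for the $\nE_i$.

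It also implies the following statement.
\begin{itemize}
\item[$(*)$] A homogeneous operator which commutes with all $\nE_i$ and strictly lowers height is zero.
\end{itemize}
To see this, take a vector of maximal height which the operator does not kill. Its image is killed by all $\nE_i$ and lies below the top, a contradiction. By \eqref{eq:EF}, the Serre elements in the $\nF_j$ commute with all $\nE_i$ \cite[Chapter 4]{Jan96}. So they vanish by $(*)$.
\end{proof}

\subsection{Integrality}

\begin{proposition}\label{prop:integral}
For $V\in\Oa$, the operators $\nE_i^{(n)}=\nE_i^n/[n]_{q_i'}!$ and $\nF_i^{(n)}=\nF_i^n/[n]_{q_i'}!$ preserve $V$.
\end{proposition}
\begin{proof}
Fix $n$ and $i$, and omit the index $i$.

\emph{Step 1: weight $n\omega$.} In $W^{\otimes n}$, the formulas \eqref{eq:coproduct} give
\[F^{(n)}w^{\otimes n}=w'^{\otimes n},\qquad E^{(n)}w'^{\otimes n}=w^{\otimes n}.\]
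So the morphisms $M_{n\omega}\to W^{\otimes n}\to A_{n\omega}$ preserving top vectors are bijective in weight $n\omega-n\alpha$, where all three modules have rank one. By Lemma \ref{lem:relations}(b), the same two formulas hold for $\nF^{(n)}$ and $\nE^{(n)}$ in $(W^\sigma)^{\otimes n}$. Iterating $J$ gives an isomorphism of lattices $(W^\sigma)^{\otimes n}\to(W^{\otimes n})^\sigma$ which fixes $w^{\otimes n}$. We conclude that
\[\nF^{(n)}1_{n\omega}\in M_{n\omega},\qquad \eps\,\nE^{(n)}(A_{n\omega})\subset\Lambda .\]

\emph{Step 2: shifting the weight.} The map \eqref{eq:shift} shows that $\eps\,\nE^{(n)}(A)\subset\Lambda$. For any $\mu$, the composite
\[M_{n\omega}\to M_\mu\otimes M_{n\omega-\mu}\xrightarrow{J^{-1}}M_\mu\otimes M_{n\omega-\mu}\xrightarrow{\id\otimes\eps}M_\mu\]
preserves top vectors and commutes with $\nF$. Hence $\nF^{(n)}1_\mu\in M_\mu$.

\emph{Step 3: arbitrary modules.} Let $x\in V_\mu$, and let $M_\mu\to A\otimes V$ be the morphism sending $1_\mu$ to $h_x$. Its composite with $(\eps\otimes\id)J_{A,V}^{-1}$ commutes with $\nF$. By Lemma \ref{lem:counit} it sends $1_\mu$ to $x$. Therefore $\nF^{(n)}x\in V$.

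The vector $J_{A,V}^{-1}h_x$ lies in the lattice $A\otimes V$ and is killed by $\nE\otimes\nK+1\otimes\nE$. Let $y_j$ be its component in $(A)_{-j\alpha}\otimes V_{\mu+j\alpha}$, where $(A)_{-j\alpha}$ is a weight space of $A$. Then $y_0=1_0\otimes x$ by Lemma \ref{lem:counit}, and
\[(1\otimes\nE)y_j=-(\nE\otimes\nK)y_{j+1}.\]
Iterating gives
\[\nE^{(n)}x=(-1)^nq'^{s}\,(\eps\,\nE^{(n)}\otimes\id)\,y_n\]
for an integer $s$ depending only on $\mu,n,i$. By Step 2 the right side lies in $V$.
\end{proof}

Thus $V^\sigma\in\Ca_\lambda$ for $V\in\Ca$, and $A^\sigma\in\Oa_\lambda$. Let $\mathcal B\subset\Oa$ be the full monoidal subcategory generated by $\Ca$ and $A$. Then $V\mapsto V^\sigma$, together with $J$, is a monoidal functor $\mathcal B^\sigma\to\Oa_\lambda$.

\begin{lemma}\label{lem:braided}
This functor is braided.
\end{lemma}
\begin{proof}
Let $R'$ be the $R$-matrix of $\Oa_\lambda$ on $V^\sigma\otimes U^\sigma$. We must show that $T=R'^{-1}R_{V,U}$ is the identity. By the hexagon identities and naturality, we may work over $\mathbb K$ and assume that $U$ is either $A$ or irreducible. In both cases the $\nE_i$ have no common kernel in $U$ below the top.

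The operator $T$ commutes with $\nE_i\otimes\nK_i+1\otimes\nE_i$, and $T-1$ strictly lowers the height in $U$. Suppose that $T\neq1$, and let $T_d$ be the non-zero component of $T-1$ which lowers this height least. Then $T_d$ commutes with every $1\otimes\nE_i$. The argument for $(*)$, applied to the second factor, gives $T_d=0$. This is a contradiction.
\end{proof}

\subsection{The local theorem}
All of the above applies with $v$ replaced by $v^\lambda$. In particular $(V^\sigma)^\tau$ is defined.

\begin{theorem}\label{thm:local}
Let $\sigma=(\lambda,f)$ and $\tau$ be elements of $\GT$.
\begin{enumerate}[(a)]
\item The assignment $V\mapsto V^\sigma$, with monoidal structure $J^\sigma$, is an isomorphism of balanced braided categories $\Ca^\sigma\to\Ca_\lambda$. It is the identity on underlying graded $\Lambda$-modules and linear maps.
\item We have $V^1=V$ and $J^1=\id$, and
\[(V^\sigma)^\tau=V^{\sigma\tau},\qquad J^{\sigma\tau}_{U,V}=J^\sigma_{U,V}\,J^\tau_{U^\sigma,V^\sigma}.\]
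\item The matrices of $J^\sigma$ and of the divided powers on $V^\sigma$ are continuous in $\sigma$. Modulo $v-1$ they are independent of $\sigma$. Over $\Lambda_\ell$ they depend only on the pro-$\ell$ images of $\lambda$ and $f$.
\end{enumerate}
\end{theorem}
\begin{proof}
(b) Let $\sigma=1$. The quasi-$R$-matrix on $U\otimes A$ lowers the height in $A$, so $(\eps\otimes\id)c_{U,A}=\id\otimes\eps$. Since $\eps m=\eps\otimes\eps$, formula \eqref{eq:J} gives $J^1=\id$. Definition \ref{def:generators} then returns $E_i$ and $F_i$.

In general, twisting Lemma \ref{lem:braided} by $\tau$ gives a braided functor $\mathcal B^{\sigma\tau}\to\Oa_\lambda^\tau$, with the same monoidal structure $J^\sigma$. It makes $A^\sigma$ an algebra in $\Oa^\tau_\lambda$. Let $A'$ be the dual Verma module of weight zero in $\Oa_\lambda$. By Lemma \ref{lem:coind}(c), the morphism $\phi\colon A^\sigma\to A'$ preserving top vectors is a map of algebras.

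Let $x\in U$ and $y\in V$. Put $\tilde h_x=(J^\sigma_{A,U})^{-1}h_x$, and define $\tilde h_y$ similarly. These vectors are singular for the new operators. By Lemma \ref{lem:counit}, $\phi\otimes\id$ takes them to the singular vectors attached to $x$ and $y$ in $\Oa_\lambda$.

Put $g=\pi^{\sigma\tau}(h_x\otimes h_y)$. A braided functor intertwines the maps $\pi$ for an algebra and for its image. Together with \eqref{eq:Jsingular}, this gives
\[(J^\sigma_{A,U\otimes V})^{-1}g=(\id\otimes J^\sigma_{U,V})\,\pi^\tau(\tilde h_x\otimes\tilde h_y),\]
where $\pi^\tau$ is formed with the algebra $A^\sigma$. Now apply $\eps\otimes\id$. The vector $g$ is singular, so by Lemma \ref{lem:counit} the left side becomes $J^{\sigma\tau}(x\otimes y)$. Since $\phi$ is an algebra map commuting with $\eps$, the right side becomes $J^\sigma J^\tau(x\otimes y)$.

It follows that $R^{\sigma\tau}_{V,U}=R^\tau_{V^\sigma,U^\sigma}$. By Lemma \ref{lem:relations}(b), the Weyl module of weight $\omega_i$ in $\Ca_\lambda$ maps to $W_i^\sigma$ compatibly with $w_i$ and $w_i'$. So Definition \ref{def:generators} gives the same operators on $(V^\sigma)^\tau$ and $V^{\sigma\tau}$.

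(a) The functor is braided by Lemma \ref{lem:braided} and invertible by (b). On the irreducible module of highest weight $\mu$, both twists act by $q'^{(\mu,\mu+2\rho)}$. So it is balanced.

(c) Formula \eqref{eq:J} is continuous in $\sigma$. Pure braids act trivially modulo $v-1$, and hence through pro-$\ell$ groups over $\Lambda_\ell$. This proves the three assertions for $J^\sigma$, on all of $\Oa$. The proof of Proposition \ref{prop:integral} expresses the divided powers over $\Lambda$ in terms of $(J^\sigma)^{\pm1}$, powers of $q^\lambda$, and maps independent of $\sigma$. So the assertions hold for them as well.
\end{proof}

\subsection{Specializations}
Let $R$ be a commutative $\Lambda$-algebra. A weight module over Lusztig's quantum group over $R$ is \emph{integrable} if each vector is killed by almost all divided powers. It need not be free over $R$.

\begin{corollary}\label{cor:order}
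Let $\lambda\in\widehat\Z^\times$, and let $t,t^\lambda\in R$ be the images of $v,v^\lambda$. There is an isomorphism between the categories of integrable modules with parameters $t$ and $t^\lambda$. It is the identity on underlying graded $R$-modules and commutes with tensor products up to natural isomorphism.

In particular, this applies to two values $q=\zeta,\zeta'$ which are roots of unity of the same order in an algebraically closed field of characteristic $p>0$.
\end{corollary}
\begin{proof}
The cyclotomic character of $\Gal(\bar\Q/\Q)\subset\GT$ is surjective, so there is an element $\sigma=(\lambda,f)$. By \cite[\S31.2]{Lus}, every integrable module over $\Lambda$ is a sum of images of tensor products of two Weyl modules. In particular it is a quotient of a direct sum of objects of $\Ca$, and the kernel is again a sum of images of such objects.

The operators $\nE_i^{(n)},\nF_i^{(n)}$ are natural on $\Ca$, so they preserve the kernel and descend. The result is independent of the presentation and natural, as one sees by covering fibre products with objects of $\Ca$. The relations pass to quotients. By naturality the operators commute with any additional action of $R$. The maps $J$ descend by right exactness of the tensor product, and $\sigma^{-1}$ gives the inverse functor.

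For the last assertion choose $t$ with $t^D=\zeta$ and $\lambda$ with $\zeta^\lambda=\zeta'$. The field $\F_p(t)$ is finite, so $v\mapsto t$ extends to $\Lambda$.
\end{proof}

\begin{remark}
The isomorphism is not claimed to be monoidal for the untwisted associators. By Theorem \ref{thm:local}, the discrepancy is $f$.
\end{remark}

\part{Galois action on factorization homology}

\section{Framed configuration spaces of algebraic curves}\label{sec:conf}
Let $X$ be a smooth geometrically connected curve over $k\subset\C$. Let $\bar k$ be the algebraic closure of $k$ in $\C$, and put $\Sigma=X(\C)$. In this section we let $\Gamma_k$ act on profinite framed braids in $\Sigma$ and check compatibility with cabling.

\subsection{Base points}
Let $Y_n(X)$ be the variety of $n$-tuples of non-zero tangent vectors at distinct points of $X$. Its complex points are homotopy equivalent to the space of oriented embeddings of $n$ discs in $\Sigma$. We view a point of $Y_n(\mathbb A^1)$ as a tuple of invertible affine maps with distinct values at $0$.

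Let $B$ be the set of pairs $b=(x,z)$, where $x\in X(\bar k)$ and $z\in\bar k(X)$ is a local parameter at $x$. For $n\ge1$, an object of $\PaRB(n)$ is a planar rooted binary tree $p$ with $n$ labelled leaves. For each edge $e$, including the root and the leaves, take variables $s_e,t_e$ and put
\[g_e(z)=\delta_e+s_e+t_ez,\qquad
L_p=\bigcup_N\bar k[[s_e,t_e^{1/N}]]\big[t_e^{-1}\big].\]
Here $\delta_e=1$ if $e$ is a right branch, and $\delta_e=0$ otherwise.

To each leaf attach the composite of the $g_e$ along its path to the root, with the root map applied last. Any two of these maps have values at $0$ which differ by a unit of $L_p$. We obtain a point $u_p\in Y_n(\mathbb A^1)(L_p)$. The inverse of the local parameter of $b$ takes it to a point $y_{b,p}\in Y_n(X)(L_p)$. Small values of the $s_e$ and small positive values of the $t_e$ give a contractible family of configurations near $x$, parenthesized according to $p$.

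\begin{definition}
The groupoid $\Pi(n)$ has as objects the pairs $(b,p)$. Its morphisms are homotopy classes of paths in $Y_n(X)(\C)$ between these configurations. The groupoid $\Pi(0)$ is the contractible groupoid on $B$. Cabling and forgetting strands make $\Pi$ a right $\PaRB$-module. We write $\widehat\Pi$ for its profinite completion.
\end{definition}

By Abhyankar's lemma, every finite \'etale cover of $Y_n(X)_{\bar k}$ splits over $y_{b,p}$. Taking sections over $L_p$ is therefore a fibre functor. The sections are algebraic, hence convergent. Evaluating them for small $s_e$ and small $t_e>0$ identifies this functor with the topological one. By the Riemann existence theorem, $\widehat\Pi(n)$ is the groupoid of isomorphisms between these fibre functors \cite{SGA1}.

The group $\Gamma_k$ acts on the coefficients of $L_p$ and sends $y_{b,p}$ to $y_{\sigma b,p}$. So it acts on $\widehat\Pi(n)$, compatibly with permutations. Taking $X=\mathbb A^1$ and the single base point $(0,z)$ gives an action on $\widehat{\PaRB}(n)$ which fixes the objects.

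\subsection{Compatibility with the operad}
We recall tangential specialization \cite[\S15]{Del}. Let $Z$ be a smooth divisor in a smooth $k$-variety $\bar Y$, and let $N^\circ$ be its normal bundle without the zero section. There is a functor $\spe$ from finite \'etale covers of $(\bar Y\setminus Z)_{\bar k}$ to those of $N^\circ_{\bar k}$. It commutes with Galois conjugation and has the following properties.
\begin{enumerate}[(i)]
\item Over $\C$ it is restriction to a punctured tubular neighbourhood.
\item Let $L\supset\bar k$ be a field. Let $g\in\bar Y(L[[t]])$ meet $Z$ transversally at $t=0$, with normal vector $\dot g$. Over $L((t))$, the pullback of a cover $W$ along $g$ is canonically isomorphic to the pullback of $\spe W$ along $t\dot g$.
\end{enumerate}
Concretely, let $\eta$ be a local equation of $Z$. After adjoining a root $\eta^{1/N}$, the cover $W$ extends to a $\mu_N$-equivariant \'etale cover. Restrict it to $Z$ and twist by the torsor of $N$-th roots of $d\eta$ on $N^\circ$. Property (ii) holds because $\eta(g)/d\eta(t\dot g)$ lies in $1+tL[[t]]$ and so has a canonical $N$-th root.

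\begin{proposition}\label{prop:conf}
For $\sigma\in\Gamma_k$ and morphisms $\gamma$ in $\widehat\Pi(n)$ and $\beta$ in $\widehat{\PaRB}(m)$,
\[\sigma(\gamma\circ_i\beta)=\sigma(\gamma)\circ_i\sigma(\beta).\]
The action on $\widehat\PaRB$ defines a homomorphism $\Gamma_k\to\GT$ with $\lambda=\chi$.
\end{proposition}
\begin{proof}
It suffices to realize $\circ_i$ by a functor between categories of covers which commutes with Galois conjugation, and to match the fibre functors equivariantly.

When an edge $e$ is merged with the next edge $e'$ away from the root, $g_eg_{e'}$ has the form prescribed for the merged edge, with
\begin{equation}\label{eq:merge}
t=t_et_{e'},\qquad s=s_e+t_e(\delta_{e'}+s_{e'}).
\end{equation}
This substitution extends to the roots of $t$. It commutes with $\Gamma_k$ and preserves the region used to define the topological base points.

If $m=0$, the operation is induced by the projection $Y_n(X)\to Y_{n-1}(X)$, which is defined over $k$. It matches the base points up to a substitution \eqref{eq:merge}.

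Let $m\ge1$. In $(TX)^{n+m-1}$, consider the smooth locus where the vectors numbered $i,\dots,i+m-1$ vanish and lie over a common point $x$, while the remaining vectors are non-zero and lie over distinct points other than $x$. Blow up its closure. Let $\bar Y$ be the union of $Y_{n+m-1}(X)$ and the open part $Z$ of the exceptional divisor which lies over this locus and represents non-degenerate configurations. A point of $N^\circ$ consists of $x$, the remaining vectors, and a framed configuration of $m$ points in $T_xX$ up to translation.

The $i$-th vector of a point of $Y_n(X)$ identifies $\mathbb A^1$ with a tangent line. This defines a $k$-morphism $Y_n(X)\times Y_m(\mathbb A^1)\to N^\circ$. By (i), applying $\spe$ and pulling back along this morphism realizes cabling.

It remains to match the base points. Let $e$ be the $i$-th leaf of $p$, and let $e'$ be the root edge of a tree $p'$ with $m$ leaves. After \eqref{eq:merge}, the point $y_{b,p\circ_ip'}$ is an arc $g$ in the variable $t_e$, over the fraction field of the series in the other variables. It meets $Z$ transversally. Moreover $t_e\dot g$ is exactly the image of $(y_{b,p},u_{p'})$, because in $y_{b,p}$ the variable $t_e$ only rescales the $i$-th vector. Property (ii) gives the required equivariant isomorphism of fibre functors.

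The case $X=\mathbb A^1$ shows that $\Gamma_k$ acts on $\widehat\PaRB$ by operad automorphisms. The twist generates the geometric fundamental group of $Y_1(\mathbb A^1)=\mathbb A^1\times\mathbb G_m$, which is $\widehat\Z(1)$. So $\lambda=\chi$.
\end{proof}

\section{Galois action on skein categories}\label{sec:skein}
We now combine the two constructions. We first describe modules over a skein category in terms of $\Pi$, then define the action, and finally specialize to formal quantizations.

\subsection{Finite modules}
Let $\Ta\subset\Ca$ be the category of \emph{tilting} modules, those with both a Weyl filtration and a dual Weyl filtration. It is a ribbon subcategory \cite{Par}. Its morphism spaces are finitely generated projective $\Lambda$-modules whose formation commutes with base change. Over each finite residue field of $\Lambda$, every indecomposable tilting module is a summand of the reduction of an object of $\Ta$ \cite[\S4]{Rou}. By \cite{Coo} and \cite[\S4]{KKMP}, the skein category computes factorization homology in $\Lambda$-linear categories:
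\[\Sk(\Sigma)\simeq\int_\Sigma\Ta .\]
The \emph{skein algebra} is $S(\Sigma)=\End_{\Sk(\Sigma)}(\emptyset)$.

\begin{definition}
A \emph{finite module} is a $\Lambda$-linear functor $\Ma$ from $\Sk(\Sigma)$ to $\Lambda$-modules of finite cardinality which is killed by an open ideal of $\Lambda$. The ring $\widehat S(\Sigma)$ is the completion of $S(\Sigma)$ with respect to the annihilators of the modules $\Ma(\emptyset)$, for finite $\Ma$.
\end{definition}

Equivalently, $\widehat S(\Sigma)$ is the endomorphism ring of the functor $\Ma\mapsto\Ma(\emptyset)$. Indeed, the submodule generated by $x\in\Ma(\emptyset)$ has value $S(\Sigma)x$ at $\emptyset$. Applying this to direct sums of copies of $\Ma$ shows that any natural endomorphism acts on $\Ma(\emptyset)$ as an element of $S(\Sigma)$.

For a tree $p$, let $p(V_1,\dots,V_n)$ denote the corresponding tensor product.

\begin{lemma}\label{lem:modules}
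The category of $\Lambda$-linear functors from $\Sk(\Sigma)$ to $\Lambda$-modules is equivalent to the category of the following data:
\begin{itemize}
\item for each $b\in B$, a $\Lambda$-linear functor $\Ma_b$ from $\Ta$ to $\Lambda$-modules;
\item for each $\gamma\colon(b,p)\to(b',p')$ in $\Pi(n)$, a natural isomorphism
\[\Ma(\gamma)\colon\Ma_b(p(V_1,\dots,V_n))\to\Ma_{b'}(p'(V_1,\dots,V_n)).\]
\end{itemize}
These isomorphisms must be compatible with composition and permutations, and $\Ma(\gamma\circ_i\beta)$ must be obtained from $\Ma(\gamma)$ by inserting the action of $\beta$ in the $i$-th argument.
\end{lemma}
\begin{proof}
Factorization homology is a left Kan extension from disjoint unions of discs \cite{AF}. So a functor out of $\int_\Sigma\Ta$ is a pseudonatural transformation between two presheaves on the category of such unions. The first sends $n$ discs to the fundamental groupoid of their embeddings in $\Sigma$. The second sends them to the category of functors from $\Ta^{\otimes n}$ to $\Lambda$-modules. Non-invertible morphisms of functors are covered by taking the arrow category as target.

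The category of discs is equivalent to the symmetric monoidal $2$-category generated by $\PaRB$. Under this equivalence the first presheaf becomes $\Pi$. The objects of $\Pi$ form the free right module on the set $B$ in arity one. Hence a pseudonatural transformation out of $\Pi$ is canonically isomorphic to a strict one, whose value on $(b,p)$ is $\Ma_b\circ p$. Strict transformations are the data listed.
\end{proof}

For a finite module, the maps $\Ma(\gamma)$ extend uniquely to $\widehat\Pi$. By continuity the compatibility with $\circ_i$ holds for profinite $\gamma$ and $\beta$.

\begin{example}\label{ex:local}
Let $R$ be a finite commutative ring, made into a $\Lambda$-algebra by $v\mapsto1$. Let $\mathcal E$ be an \'etale $G(R)$-torsor on $X_{\bar k}$. Define $\Ma_{\mathcal E,b}(V)$ as the fibre at $b$ of the local system associated with $V\otimes_\Lambda R$. A braid acts by parallel transport along its strands. This is a finite module $\Ma_{\mathcal E}$, on which a closed skein acts by its Wilson loop value.
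\end{example}

\subsection{The global theorem}
Restriction of scalars along $v\mapsto v^\lambda$ identifies $\Ca_\lambda$ with $\Ca$. Composing with Theorem \ref{thm:local} gives a semilinear isomorphism $\Psi_\sigma\colon\Ca^\sigma\to\Ca$. It takes multiplication by $v^\lambda$ to multiplication by $v$, and $\Psi_{\sigma\tau}=\Psi_\tau\Psi_\sigma$ as monoidal functors.

It preserves singular vectors. It also preserves the homogeneous functionals which kill the images of the $F_i$, since these come from morphisms to dual Verma modules. The same holds for its inverse. So $\Psi_\sigma$ preserves the representing objects, which are the Weyl and dual Weyl modules. It is the identity on underlying groups, and therefore preserves $\Ta$.

\begin{theorem}\label{thm:global}
Let $X$ be a smooth geometrically connected curve over $k\subset\C$, and let $\Sigma=X(\C)$. There is a right action $\Ma\mapsto\Ma^\sigma$ of $\Gamma_k$ on the category of finite $\Sk(\Sigma)$-modules, with $\Ma^\sigma(\emptyset)=\Ma(\emptyset)$. It induces a left action on $\widehat S(\Sigma)$ by automorphisms of profinite rings. Moreover:
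\begin{enumerate}[(a)]
\item $\sigma(v)=v^{\chi(\sigma)}$.
\item $\Ma_{\mathcal E}^\sigma\cong\Ma_{\sigma^*\mathcal E}$. Here $\sigma^*\mathcal E$ is the Galois conjugate whose parallel transport along $\gamma$ is that of $\mathcal E$ along $\sigma(\gamma)$.
\item For each skein $a\in S(\Sigma)$, the map $\sigma\mapsto\sigma(a)$ is continuous.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $\sigma$ also for its image in $\GT$. Let $\Ma$ be finite. By Proposition \ref{prop:conf}, the functors $\Ma_{\sigma b}$ and the maps $\Ma(\sigma\gamma)$ satisfy the conditions of Lemma \ref{lem:modules} for the twisted category $\Ta^\sigma$. Transport them along $\Psi_\sigma\colon\Ta^\sigma\to\Ta$. Explicitly, put
\[\Ma^\sigma_b(\Psi_\sigma V)=\Ma_{\sigma b}(V),\qquad
\Ma^\sigma(\gamma)=\Ma^\sigma_{b'}(J_{p'})^{-1}\circ\Ma(\sigma\gamma)\circ\Ma^\sigma_b(J_p),\]
where $J_p\colon p(\Psi_\sigma V_1,\dots,\Psi_\sigma V_n)\to\Psi_\sigma\,p(V_1,\dots,V_n)$ is the iterated monoidal structure. Since $\Psi_\sigma$ is balanced and braided, $\Ma^\sigma$ is a finite module. Theorem \ref{thm:local}(b) gives $\Ma^1=\Ma$ and $(\Ma^\sigma)^\tau=\Ma^{\sigma\tau}$.

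The values at the unit object are identified with each other by $\Pi(0)$. So $\Ma^\sigma(\emptyset)=\Ma(\emptyset)$ as abelian groups, compatibly with the group law. For $a\in\widehat S(\Sigma)$, let $\sigma(a)$ act on $\Ma(\emptyset)$ as $a$ acts on $\Ma^\sigma(\emptyset)$. This defines the left action.

(a) The scalar $v$ acts on $\Ma^\sigma$ as $v^{\chi(\sigma)}$ acts on $\Ma$.

(b) By Theorem \ref{thm:local}(c), both $\Psi_\sigma$ and $J$ are the identity modulo $v-1$. So $\gamma$ acts on $\Ma_{\mathcal E}^\sigma$ by transport along the strands of $\sigma\gamma$. The projection $Y_n(X)\to X^n$ is defined over $k$, so these strands are the Galois conjugates of those of $\gamma$.

(c) Fix $\Ma$, killed by an ideal $\mathfrak a=(N,v^N-1)$. By base change for morphisms of tilting modules, each $\Ma_b$ factors through $V\mapsto V/\mathfrak aV$. The skein $a$ is a finite combination of braids and morphisms of $\Ta$. Its action on $\Ma^\sigma(\emptyset)$ involves finitely many objects, maps $J$ modulo $\mathfrak a$, and braids $\sigma\gamma$ acting on finite sets. All of these are locally constant in $\sigma$.
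\end{proof}

\begin{corollary}
Let $\Sigma$ be a connected oriented surface of finite type. Let $t,t'$ be units of a finite commutative ring $R$ which generate the same subgroup. The skein categories of $\Sigma$ over $R$ at $v=t$ and $v=t'$ have $R$-linearly equivalent categories of finite modules.
\end{corollary}
\begin{proof}
Realize the interior of $\Sigma$ by a curve over $\Q$, and choose $\sigma$ with $t^{\chi(\sigma)}=t'$. The functor $\Ma\mapsto\Ma^\sigma$ carries along any additional action of $R$.
\end{proof}

\subsection{Formal quantizations and Frobenius}
We now pass to the factor $\Lambda_\ell=\Z_\ell[[v-1]]$, with maximal ideal $\mathfrak m$. It embeds in $\Q_\ell[[\hbar]]$ by $v=e^\hbar$. The next result shows that our completion is the ordinary one in this setting.

\begin{proposition}\label{prop:completion}
The ring $\widehat S(\Sigma)\otimes_\Lambda\Lambda_\ell$ is the completion of $S(\Sigma)\otimes_\Lambda\Lambda_\ell$ with respect to all ideals of finite index.
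\end{proposition}
\begin{proof}
A finite module $N$ over $S(\Sigma)\otimes\Lambda_\ell$ is killed by a power of $\mathfrak m$. It is the value at $\emptyset$ of the functor $\Hom(\emptyset,-)\otimes_{S(\Sigma)}N$. This functor is finite if each $\Hom(\emptyset,V)\otimes_\Lambda\Lambda_\ell/\mathfrak m$ is finitely generated over $S(\Sigma)$. So we may work over $\F_\ell$ with $v=1$.

Skeins can be moved off a disc, so we may assume that $\Sigma$ is open, with fundamental group free of rank $r$. The coend formula for excision \cite[\S3.5]{KKMP} gives
\[\Hom(\emptyset,V)=\int^{T_1,\dots,T_r}\Big(V\otimes\bigotimes_jT_j^*\otimes T_j\Big)^G ,\]
where the $T_j$ run over tilting $G$-modules. We claim that
\[\int^T(Q\otimes T^*\otimes T)^G=(Q\otimes\F_\ell[G])^G\]
whenever $Q$ has a good filtration.

Truncate to a finite saturated set of dominant weights, with generalized Schur algebra $C$. Let $T$ be a full tilting module and $C'=\End_G(T)$. The algebra $C'$ is split and has finite global dimension, and $\mathrm{RHom}_{C'}(T,T)=C$ \cite{Rin}. A finite projective bimodule resolution of $C'$ therefore gives a finite resolution of $C^*\subset\F_\ell[G]$ by summands of sums of copies of $T^*\otimes T$. After tensoring with $Q$, these terms have good filtrations and hence no higher $G$-cohomology \cite[II.4]{Jan03}. So taking invariants preserves exactness. This computes the truncated coend, and the claim follows by taking the union over all truncations.

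Iterating gives $\Hom(\emptyset,V)=(V\otimes\F_\ell[G^r])^G$. By the theorems of Haboush and Nagata, this is finitely generated over $\F_\ell[G^r]^G$.
\end{proof}

Let $\mathfrak o$ be a henselian discrete valuation ring with fraction field $k\subset\C$ and finite residue field $\F$ of characteristic different from $\ell$. Let $X$ be the generic fibre of a smooth projective curve over $\mathfrak o$ with geometrically connected special fibre $X_0$. Every smooth projective geometrically connected curve over $\F$ occurs in this way.

Call a finite module over $\Lambda_\ell$ \emph{unramified} if, for every $n$, the kernel of
\[\pi_1(Y_n(X)_{\bar k})\to\pi_1(X_{0,\bar\F})^n\]
acts on its values through $\ell$-groups. This class is closed under subquotients and extensions. It contains $\Ma_{\mathcal E}$ whenever $\mathcal E$ comes from $X_{0,\bar\F}$ and its coefficient ring has $\ell$-power order. It thus describes the quantized formal neighbourhoods of these local systems. Let $\widehat S^{\mathrm{ur}}_\ell$ be the corresponding quotient of $\widehat S(\Sigma)$.

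\begin{corollary}\label{cor:frob}
The group $\Gamma_k$ acts on $\widehat S^{\mathrm{ur}}_\ell$ through $\Gal(\bar\F/\F)$. The arithmetic Frobenius sends $v$ to $v^{|\F|}$, and at $v=1$ it induces Frobenius conjugation of local systems on $X_{0,\bar\F}$.
\end{corollary}
\begin{proof}
The kernels above are Galois stable, so $\Gamma_k$ preserves the unramified modules. Let $\sigma$ lie in the inertia group. The monodromy of an unramified module on any of its values is trivialized by a cover $W\to Y'\to Y_n(X)_{\bar k}$ of the following form. The cover $Y'$ is pulled back from an \'etale cover of the $n$-th power of the model over the strict henselization $\mathfrak o^{\mathrm{sh}}$, and $W\to Y'$ is Galois with group an $\ell$-group.

The Fulton--MacPherson compactification, together with projective completion of the tangent lines, compactifies $Y_n$ with a relative normal crossings boundary. Its pullback does the same for $Y'$. By prime-to-the-characteristic specialization \cite[XIII]{SGA1}, $W$ extends over $\mathfrak o^{\mathrm{sh}}$.

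Choose $b\in B$ given by a section over $\mathfrak o^{\mathrm{sh}}$ and a relative local parameter. By Abhyankar's lemma, the sections of $W$ over the points $y_{b,p}$ have coefficients in $\mathfrak o^{\mathrm{sh}}$. So $\sigma$ fixes $W$ and its fibres. It follows that $\Ma(\sigma\gamma)=\Ma(\gamma)$ for unramified $\Ma$ and all braids $\gamma$ based at $b$.

The same argument for $\mathbb A^1$ shows that $\lambda$ and $f$ have trivial pro-$\ell$ images. By Theorem \ref{thm:local}(c), $\Psi_\sigma$ and $J$ are then the identity over $\Lambda_\ell$. Hence $\sigma$ acts trivially on $\widehat S_\ell^{\mathrm{ur}}$. The remaining assertions are parts (a) and (b) of Theorem \ref{thm:global}.
\end{proof}

\end{document}
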